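\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{{\bf E}}
\renewcommand{\P}{{\bf P}}
\newcommand{\one}{{\bf 1}}
\newcommand{\Trees}{{\bf T}}
\newcommand{\eps}{\epsilon}
\newcommand{\tmax}{\theta_{\max}}
\renewcommand{\phi}{\varphi}

\begin{document}
\title[Phylogeny on both sides of the phase transition]
{The sample complexity of phylogeny on both sides of the phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to constant factors, how many samples are needed to
reconstruct a phylogeny on $n$ leaves. The tree is arbitrary, except that its
internal degrees are at least $b+1$, and its edge parameters are arbitrary
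numbers in an interval $[\theta,\tmax]\subset(0,1)$.

For the Cavender-Farris-Neyman model the answer is $\log n$ if $b\theta^2>1$,
$\log^3 n$ if $b\theta^2=1$, and $n^{2\gamma}$ if $b\theta^2=b^{-\gamma}<1$.
For every equal-input model, and so for the Potts model with any number of
colors, it is $\log n$ above the threshold for root reconstruction and
$n^{2\gamma}$ below it, even when that threshold is not the Kesten-Stigum
bound. For these models this proves a conjecture of Mossel, except for the
convergence of the constant in front of $\log n$. The order $n^{2\gamma}$ in
the unordered phase, and the order $\log n$ for $b\theta^2>1$, hold for all
reversible models.
\end{abstract}
\maketitle

\section{Introduction}

The amount of data needed to reconstruct an evolutionary tree depends on how
well the leaves remember the colors of their ancestors. Following a conjecture
of Steel, Mossel \cite{M04} proved that for balanced trees and two symmetric
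colors this amount changes from logarithmic to polynomial at the extremality
threshold of the Ising model.

In this paper we find the polynomial and the behavior at the threshold. We also
locate the transition for models with more colors. We assume neither that the
tree is balanced nor that its edge lengths lie on a grid.

\subsection{Definitions}
Let $Q$ be an irreducible rate matrix on the colors $[q]=\{1,\dots,q\}$,
$q\ge2$, reversible with respect to $\pi$ and scaled so that its second
eigenvalue is $-1$. For $0<\theta<1$ put $M_\theta=\exp(Q\log(1/\theta))$.
This matrix has positive entries and second eigenvalue $\theta$, and
$M_\theta M_{\theta'}=M_{\theta\theta'}$. The model is an {\em equal-input}
model if
\[
M_\theta=\theta I+(1-\theta)\one\pi .
\]
Every model with two colors is of this form. Uniform $\pi$ gives the Potts
model, which is the Cavender-Farris-Neyman (CFN) model for $q=2$ and the
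Jukes-Cantor model for $q=4$.

Consider a tree with a parameter $\theta(e)$ on each edge. A {\em sample}
$\sigma$ is generated by coloring one vertex according to $\pi$ and applying
$M_{\theta(e)}$ along each edge $e$, moving away from that vertex. By
reversibility the choice of the vertex does not matter. We observe $k$
independent samples $\sigma^1,\dots,\sigma^k$ at the leaves.

\begin{Definition}
Fix $b\ge2$ and $0<\theta\le\tmax<1$. Let $\Trees_n$ be the family of all
unrooted trees with leaves labeled $1,\dots,n$, internal degrees at least
$b+1$, and parameters $\theta(e)\in[\theta,\tmax]$. Let $k^*(n,\delta)$ be the
least $k$ for which some function of $k$ samples returns the leaf-labeled
topology with probability at least $1-\delta$, for every member of $\Trees_n$.
\end{Definition}

The data $Q,b,\theta,\tmax$ are known to the algorithm. All constants,
including $c,C$ and those implicit in $O(\cdot)$ and $\asymp$, depend on these
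data only. Throughout, $0<\delta\le1/2$, $n$ is larger than a constant, and
\[
\gamma=\log_b\frac1{b\theta^2}.
\]

On the $b$-ary tree with root $\rho$ and all parameters equal to $\theta$, let
\[
\Lambda_h(a)=\frac{\P[\sigma_\rho=a\mid\text{colors at level }h]}{\pi_a},
\qquad
\chi_h=\E\sum_a\pi_a(\Lambda_h(a)-1)^2 .
\]
We call $\theta$ {\em unordered} if $\chi_h\to0$, that is, if the free measure
is extremal. Otherwise $\theta$ is {\em ordered}. The Kesten-Stigum bound says
that $\theta$ is ordered when $b\theta^2>1$ \cite{KS,MP}. For an equal-input
model there is a threshold $\theta_c\le b^{-1/2}$ such that all
$\theta>\theta_c$ are ordered and all $\theta<\theta_c$ are unordered
\cite{M01}.

\subsection{Mossel's conjecture and earlier work}
The conjecture in \cite[Section 1.2]{M04} predicts that, for fixed $\delta$,
the number of samples is $(c(\theta)+o(1))\log n$ in the ordered phase and
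$n^{c(\theta)+o(1)}$ in the unordered phase. It proposes two candidates for
the critical value: the extremality threshold, and $b^{-1/2}$. No finite number
of samples suffices if the $\theta(e)$ may approach $0$ or $1$, so we read the
conjecture as a statement about $k^*$.

For the CFN model on balanced trees, \cite{M04} gives $O(\log n)$ when
$b\theta^2>1$. When $b\theta^2<1$ it gives the lower bound $n^{\gamma-o(1)}$
and the upper bound $n^{4\gamma+o(1)}$. For general trees, polynomial upper
bounds go back to \cite{ESSW}.

Later work has concentrated on binary trees with $2\theta^2>1$. Daskalakis,
Mossel and Roch \cite{DMR} proved Steel's conjecture for all such trees with
discretized edge lengths, and Mihaescu, Hill and Rao \cite{MHR} gave a faster
algorithm for the CFN model. With discretized lengths, Roch \cite{Roch} treated
all reversible models, and Roch and Sly \cite{RS} analyzed maximum likelihood.
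Without discretization, Mossel, Roch and Sly \cite{MRS13} obtained
$O(\log^2n)$ for reversible models on balanced trees. They asked whether
$O(\log n)$ is possible, and about general trees.

The same authors \cite{MRS11} went beyond the Kesten-Stigum bound. For each
$\theta>1/2$, they showed that $O(\log n)$ samples suffice for the Potts model
on balanced binary trees once $q$ is large enough. They also proved a lower
bound $n^{\Omega(1)}$ for reversible models when $\theta$ is unordered and
$2\theta^2<1$, and asked whether the phylogenetic threshold is $\theta_c$.

\subsection{The phase transition}
Our first theorem answers the last question and identifies the polynomial.

\begin{Theorem}\label{thm:main}
For every equal-input model,
\[
k^*(n,\delta)\asymp
\begin{cases}
\log(n/\delta)&\text{if }\theta>\theta_c,\\
n^{2\gamma}\log(1/\delta)&\text{if }\theta<\theta_c.
\end{cases}
\]
\end{Theorem}

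Thus extremality decides where the transition occurs, and the second eigenvalue
decides the exponent. For the Potts model with $q\ge5$ we have
$\theta_c<b^{-1/2}$ \cite{Sly}, so the exponent jumps at $\theta_c$. For the
CFN model $\theta_c=b^{-1/2}$, and a recent preprint \cite{OAI} obtains the
same value for the Jukes-Cantor model. In the CFN case we also settle the
critical point.

\begin{Theorem}\label{thm:crit}
For the CFN model with $b\theta^2=1$,
\[
k^*(n,\delta)\asymp\log^2n\,\log(n/\delta).
\]
\end{Theorem}

Much of this picture holds for every $Q$.

\begin{Theorem}\label{thm:gtr}
For every reversible model the following hold.
\begin{itemize}
\item[I.] If $b\theta^2>1$, then $k^*(n,\delta)\asymp\log(n/\delta)$.
\item[II.] If $b\theta^2=1$, then $k^*(n,\delta)=O(\log^2n\,\log(n/\delta))$.
\item[III.] If $b\theta^2<1$, then $k^*(n,\delta)=O(n^{2\gamma}\log(1/\delta))$.
If in addition $\theta$ is unordered, then
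$k^*(n,\delta)\asymp n^{2\gamma}\log(1/\delta)$.
\end{itemize}
\end{Theorem}

For known $Q$, part I gives the sample bound asked for in \cite{MRS13}, on all
trees. When $n=(b+1)b^H$, all our lower bounds hold already for balanced
$(b+1)$-regular trees with $\theta(e)=\theta$ on every edge. On balanced trees,
meaning those with a vertex equidistant from all leaves, all our upper bounds
are attained with a number of arithmetic operations polynomial in $n$ and $k$.

Some questions remain open. We do not prove that $k^*/\log n$ converges in the
ordered phase. For unbalanced trees our algorithm ends with an exhaustive
search. Finally, our bounds need not match at $\theta=\theta_c$ outside the CFN
model, or for ordered $\theta\le b^{-1/2}$ outside the equal-input models.

\subsection{Paper outline}
Section \ref{sec:four} shows that a tree is determined by rough estimates of
the correlations between its subtrees. Because of this, estimators have to be
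analyzed only on subtrees of the true tree. Section \ref{sec:log} constructs
such estimators for $\theta>\theta_c$. Section \ref{sec:lower} contains the
lower bounds and can be read on its own. Section \ref{sec:maj} studies linear
estimators, and Section \ref{sec:final} completes the proofs.

\section{Four point condition for general trees}\label{sec:four}

By a {\em rooted tree} we mean a rooted topology whose leaves have distinct
labels in $[n]$ and whose other vertices have at least $b$ children. Write
$|A|$ for the number of leaves of $A$. Write $A_1,A_2,\dots$ for the subtrees
at the children of its root, in increasing order of size, with ties broken by
the smallest label. Two rooted trees are {\em disjoint} if they share no label.

Deleting an edge from $T\in\Trees_n$ leaves two components, which we root at
the endpoints of that edge. These are the {\em clades} of $T$. There are fewer
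than $4n$ of them, and disjoint clades share no vertex. For vertices $u,v$ let
$\theta(u,v)$ be the product of the $\theta(e)$ along the path between them.
For clades, $\theta(A,B)$ and $\sigma_A$ refer to the roots.

\begin{Definition}
A {\em score} is a real function $\hat c$ on pairs of disjoint rooted trees.
A topology $T$ with internal degrees at least $b+1$ is
{\em $(s,\eps)$-consistent} with $\hat c$ if there are edge parameters in
$[\theta,\tmax]$ and numbers $s_A\in[s,1/s]$ such that
\[
|\hat c(A,B)-s_As_B\,\theta(A,B)|\le\eps
\qquad\text{for all disjoint clades $A,B$ of $T$.}
\]
\end{Definition}

\begin{Theorem}\label{thm:unique}
For every $0<s\le1$ there is $\eps=\eps(s,\theta,\tmax)>0$ such that at most
one topology is $(s,\eps)$-consistent with a given score. If there is one and
it is balanced, it can be found in polynomial time from polynomially many
values of the score.
\end{Theorem}

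Roch and Sly \cite{RS} also compare two trees through the subtrees they have in
common. We need much less than their quantitative estimate, and a counting
argument is enough.

\begin{proof}
Write $w(A,B)=s_As_B\theta(A,B)$. If the roots of $A$ and $B$ are at graph
distance $d$, then
\[
s^2\theta^d\le w(A,B)\le s^{-2}\tmax^d .
\]
Fix an integer $R\ge2$ with $s^{-2}\tmax^R<s^2\theta^2/2$, and let
$f=\log(1/\tmax)$. Choose $\eps\le s^2\theta^2/4$ so small that
\begin{equation}\label{eq:eps}
w\ge s^2\theta^{3R+4},\quad |w-w'|\le2\eps
\quad\Longrightarrow\quad w'>0,\quad |\log w-\log w'|<f/4 .
\end{equation}
For four disjoint clades, say that the {\em split} $AB|XY$ holds if the path
from $A$ to $B$ shares no vertex with the path from $X$ to $Y$. The four point
statistic
\begin{equation}\label{eq:four}
\log\frac{w(A,B)\,w(X,Y)}{w(A,X)\,w(B,Y)}
\end{equation}
does not depend on the numbers $s_A$. It is at least $2f$ if $AB|XY$ holds, and
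at most $0$ otherwise.

Suppose that $T\ne T'$ are both consistent. Call a rooted tree {\em common} if
it is a clade of both. Single leaves are common, and so is every clade inside
a common clade. No two common clades $A,B$ cover all the leaves. Indeed, the
clade of $T$ complementary to $A$ would then lie inside $B$, and both $T$ and
$T'$ would be obtained by joining its root to the root of $A$. Any two clades
of a tree are nested, are disjoint, or cover all the leaves. Hence the maximal
common clades partition the leaves.

Contract each maximal common clade to a leaf. This gives trees $\bar T$ and
$\bar T'$ on the same leaves, with internal degrees at least $3$, whose only
common clades are single leaves. Their functions $w$ differ by at most $2\eps$
on pairs of leaves. By the choice of $R$ and $\eps$:
\begin{itemize}
\item[(a)] Leaves at distance $2$ in one tree are within distance $R$ in the
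other.
\item[(b)] Four leaves which are pairwise within distance $3R+4$ in one tree
have the same splits in both.
\end{itemize}
Neither tree is a star, since by (b) the other would be the same star. Call an
internal vertex a {\em tip} if it has exactly one internal neighbor. We show
that $\bar T'$ has more tips than $\bar T$. By symmetry this is a
contradiction.

For a tip $v$ of $\bar T$, let $S_v$ be the set of leaves adjacent to $v$, so
that $|S_v|\ge2$. Let $\Sigma_v$ be the subtree of $\bar T'$ spanned by $S_v$.
By (a) it has diameter at most $R$. Each of its vertices lies on a path between
two leaves of $S_v$. Note also that in $\bar T$ the split $uu'|xy$ holds
whenever $u,u'\in S_v$ and $x,y\notin S_v$.

{\em The subtrees $\Sigma_v$ are vertex-disjoint.} If $\Sigma_v$ met
$\Sigma_{v'}$, some path between $u,u'\in S_v$ would meet some path between
$x,y\in S_{v'}$. These four leaves would be pairwise within distance $2R$ in
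$\bar T'$, contradicting (b).

An {\em exit} of $\Sigma_v$ is an edge $(t,h)$ of $\bar T'$ with
$t\in\Sigma_v$ and $h\notin\Sigma_v$. Here $t$ is necessarily internal. The
exit is {\em deep} if no leaf on the side of $h$ is within distance $R+1$ of
$h$.

{\em Every $\Sigma_v$ has a deep exit.} There is at least one exit, because
some leaf is outside $S_v$. Suppose that none is deep. Two different exits
would lead to leaves $x,y$ within distance $R+2$ of $\Sigma_v$. The path from
$x$ to $y$ meets $\Sigma_v$, so $uu'|xy$ would fail in $\bar T'$ for some
$u,u'\in S_v$, contradicting (b). So there is a single exit $(t,h)$, leading to
a leaf $x$ within distance $R+2$ of $t$. Every internal vertex of $\bar T'$ in
$\Sigma_v$ now has all its edges in the subtree spanned by $S_v\cup\{x\}$. Two
such vertices would produce a split of four leaves of $S_v\cup\{x\}$. There is
no such split in $\bar T$, so by (b) the only such vertex is $t$. Then $S_v$
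forms the same clade in both trees, which is impossible.

Choose a deep exit $(t_v,h_v)$ for each tip $v$ of $\bar T$. The vertices $h_v$
are distinct. Indeed, if $h_v=h_{v'}$ with $v\ne v'$, then $t_v\ne t_{v'}$, so
$\Sigma_{v'}$ lies beyond the exit $(t_v,h_v)$ and contains a leaf within
distance $R+1$ of $h_v$. Moreover, each $h_v$ is internal and has only internal
neighbors. Thus in the tree formed by the internal vertices of $\bar T'$, all
the $h_v$ have degree at least $3$. A tree with at least two vertices has more
vertices of degree $1$ than of degree at least $3$. Its vertices of degree $1$
are here the tips of $\bar T'$. This proves uniqueness.

Now let $T$ be consistent and balanced. We proceed level by level, as in
\cite{M04}. Suppose the clades of height $h$ below the center of $T$ are known.
Call two of them {\em close} if their score is at least $s^2\theta^2-\eps$.
Siblings are close, and close clades are within distance $R$. Every clade has a
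sibling. So $A$ and $B$ are siblings if and only if they are close and there
are no further clades $X$ close to $A$ and $Y$ close to $B$ with $AX|BY$. By
\eqref{eq:eps}, such a split is decided by computing its four point statistic
from $\hat c$ and comparing with $f$. This gives the clades of height $h+1$. We
stop when all the current clades are siblings.
\end{proof}

To prove an upper bound, it is therefore enough to compute from the samples a
score with which the true tree is likely to be $(s,\eps)$-consistent. The
values of the score on rooted trees that are not clades of the true tree are
irrelevant.

\section{Logarithmic reconstruction for $\theta>\theta_c$}\label{sec:log}

In this section the model is an equal-input model.

\begin{Proposition}\label{prop:log}
Let $\theta>\theta_c$. There is $s>0$ with the following property. For every
$\eps>0$, one can define from $O_\eps(\log(n/\delta))$ samples a score with
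which the true tree is $(s,\eps)$-consistent with probability at least
$1-\delta$. Each value of the score is computable in polynomial time.
\end{Proposition}

We pass messages from a finite alphabet up the tree. For the CFN model with
known parameters, quantized belief propagation is analyzed in \cite{JKLM}. Our
parameters are unknown, so we compress each message in the way that best
preserves its empirical joint law with the message of a sibling. The
construction is symmetric in the samples, which lets us reuse them at all
levels.

A {\em channel} is a Markov kernel from the colors to some alphabet, which is
finite except for the channel $W_\infty$ below. Write $V\succeq W$ if $W=VK$
for a Markov kernel $K$. The channel $U_1\otimes\dots\otimes U_b$ applies the
$U_i$ independently to the same color. The relation $\succeq$ is preserved by
$\otimes$ and by left multiplication by $M_\beta$. Moreover
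$U\succeq M_\beta U$, since
\begin{equation}\label{eq:degrade}
M_\beta U=U\bigl(\beta I+(1-\beta)\one\pi U\bigr).
\end{equation}
In this section $\|\cdot\|$ is the sum of the absolute values of the entries.
It does not increase under right multiplication by a stochastic matrix.

Merging colors turns an equal-input model into another one with the same edge
parameters. We are free to do this to the samples.

\begin{Lemma}\label{lem:fixed}
Let $\theta>\theta_c$. After merging some colors, so that $q\ge2$ remain, there
are a channel $W$ of rank $q$ and a number $\zeta>0$ with the following
property. If $U,V$ are channels, $U\succeq(M_\theta W)^{\otimes b}$, and
$\|VK-U\|\le\zeta$ for some stochastic matrix $K$, then $V\succeq W$.
\end{Lemma}

\begin{proof}
Choose $\beta<1$ such that $\theta'=\beta^2\theta$ is ordered, and consider the
infinite $b$-ary tree with parameter $\theta'$. By the Markov property
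$\Lambda_h$ is a backward martingale. Let $\Lambda$ be its limit and $\mu$ the
law of $\Lambda$. The channel from $\sigma_\rho$ to $\Lambda$ is
$W_\infty(a,d\ell)=\ell(a)\mu(d\ell)$. Let $\Lambda^{(j)}$ be the corresponding
limits at the children of $\rho$. By Bayes' rule, $\Lambda$ is the normalized
coordinatewise product of the vectors $M_{\theta'}\Lambda^{(j)}$. Therefore
\begin{equation}\label{eq:bp}
(M_{\theta'}W_\infty)^{\otimes b}\succeq W_\infty .
\end{equation}

Let $S$ be the linear span of the support of $\mu$. It contains
$\one=\int\ell\,d\mu$, so $M_{\theta'}S=S$. The joint law of the
$\Lambda^{(j)}$ has a positive density with respect to the product of $b$
copies of $\mu$. Hence $\prod_jM_{\theta'}\ell_j\in S$ for all
$\ell_1,\dots,\ell_b$ in the support. By multilinearity $S$ is an algebra, so
it consists of all functions that are constant on the blocks of some partition
of the colors. There are at least two blocks because $\theta'$ is ordered.
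Merge the colors in each block. Then \eqref{eq:bp} still holds, and the support
of $\mu$ spans $\mathbb R^q$.

Partition the support, up to a null set, into finitely many cells of positive
measure. Let $\bar\ell$ be the barycenter of the cell containing $\ell$, and
let $W_0$ be the channel that reports the cell of $\Lambda$. If the cells are
small, $W_0$ has rank $q$. There are then functions $g_a$ of the cell with
$\sum_zW_0(a',z)g_a(z)=1_{a=a'}$, and the same functions serve for every
refinement of the partition. After refining enough,
\[
K_1(z,d\ell)=\beta\mu(d\ell\mid z)+
\Bigl[1-\beta+\beta\sum_ag_a(z)\bigl(\ell(a)-\bar\ell(a)\bigr)\Bigr]\mu(d\ell)
\]
is nonnegative. It has total mass $1$, and
\[
W_0K_1(a,d\ell)=(\beta\ell(a)+1-\beta)\mu(d\ell)=M_\beta W_\infty(a,d\ell).
\]
Put $W=M_\beta W_0$, which has rank $q$. Then
$M_\theta W\succeq M_{\theta'}W_\infty$, so by \eqref{eq:bp},
\[
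(M_\theta W)^{\otimes b}\succeq W_\infty\succeq W_0 .
\]

Let $V$ be as in the statement. Then $V\succeq W'$ for a channel $W'$ with
$\|W'-W_0\|\le\zeta$. By \eqref{eq:degrade}, $W=W_0K_0$ for a stochastic matrix
$K_0$ with positive entries. For small $\zeta$, the matrix $W'$ has a right
inverse $G$ of bounded norm. The matrix $K_2=K_0+G(W_0-W')K_0$ has row sums
$1$, and it is positive when $\zeta$ is small. Since $W'K_2=W$, we get
$V\succeq W$.
\end{proof}

We identify a map between alphabets with its stochastic $0$-$1$ matrix.

\begin{Lemma}\label{lem:compress}
For every $\omega>0$ there is $N\ge q$ such that, for every channel $U$, there
are a map $F$ from its alphabet to $[N]$ and a stochastic matrix $K$ with
$\|U-UFK\|\le\omega$.
\end{Lemma}

\begin{proof}
Write column $y$ of $U$ as $m_yp_y$, where $p_y$ is a probability vector. Then
$\sum_ym_y=q$. Cut the simplex into $N$ pieces of diameter at most $\omega/q$,
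and let $F(y)$ be the piece containing $p_y$. Given a piece, let $K$ choose a
symbol $y$ in it with probability proportional to $m_y$. Column $y$ of $UFK$ is
$m_y$ times an average of vectors in the same piece as $p_y$.
\end{proof}

We now define a sequence $y_A\in\mathcal M^k$ for every rooted tree $A$, where
$\mathcal M=[N]^b$. Regard the colors as elements of $\mathcal M$. If $A$ is a
leaf, $y_A$ is its observed sequence. Otherwise, for $1\le i\le b$ let $i'$ be
the cyclic successor of $i$ in $[b]$, and let $\hat P_i$ be the empirical joint
law of $(y_{A_{i'}},y_{A_i})$, written as a matrix. By a fixed rule depending
on $\hat P_i$ only, choose a map $F_i:\mathcal M\to[N]$ and a stochastic matrix
$K_i$ that minimize
\[
\|\hat P_i-\hat P_iF_iK_i\| .
\]
This takes a bounded number of linear programs of bounded dimension. Set
\[
y_A^t=\bigl(F_1(y^t_{A_1}),\dots,F_b(y^t_{A_b})\bigr),\qquad 1\le t\le k .
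\]

For a clade $A$ of the true tree, let $V_A(a,y)$ be the fraction of indices $t$
with $y^t_A=y$ among those with $\sigma^t_A=a$. If there are no such indices,
let row $a$ be the point mass at $a$. The {\em empirical channel} $V_A$ is
random, and is used only in the analysis.

\begin{Lemma}\label{lem:types}
Let $B_1,\dots,B_m$ be disjoint clades, $m\le b$, and let $v$ be a vertex
outside them or one of their roots. Let $P$ be the law obtained by drawing
$(\sigma_v,\sigma_{B_1},\dots,\sigma_{B_m})$ from the model and applying the
channels $V_{B_i}$ independently to the last $m$ coordinates. For every
$\xi>0$, the empirical law $\hat P$ of $(\sigma_v,y_{B_1},\dots,y_{B_m})$
satisfies
\[
\P[\|\hat P-P\|>\xi]\le Ce^{-ck},
\]
where $c$ and $C$ may depend on $\xi$ and $N$.
\end{Lemma}

\begin{proof}
The empirical law of $(\sigma_v,\sigma_{B_1},\dots,\sigma_{B_m})$ is close to
its mean, except with exponentially small probability. Condition on these
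sequences and on the $V_{B_i}$. The sequences $y_{B_i}$ are then independent,
by the Markov property. Permuting the samples permutes the entries of $y_{B_i}$
in the same way. So the conditional law of $y_{B_i}$ is invariant under all
permutations that preserve the sequence $\sigma_{B_i}$. In other words, on each
set $\{t:\sigma^t_{B_i}=a\}$ it is a uniformly random arrangement of symbols
with frequencies $V_{B_i}(a,\cdot)$.

Reveal $y_{B_1},\dots,y_{B_m}$ in turn. Before revealing $y_{B_i}$, partition
$[k]$ according to the values of all sequences revealed so far. In a class $I$
on which $\sigma_{B_i}=a$, the number of occurrences of a symbol $y$ is
hypergeometric with mean $|I|V_{B_i}(a,y)$. By Hoeffding's inequality for
sampling without replacement \cite{Hoe}, it deviates from its mean by more than
$\xi'k$ with probability at most $2e^{-2\xi'^2k}$. The numbers of steps,
classes and symbols are bounded, so we may take $\xi'$ to be a small multiple
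of $\xi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:log}]
Let $W$ and $\zeta$ be given by Lemma \ref{lem:fixed}. Put
$D=\operatorname{diag}(\pi)$ and $\pi_*=\min_a\pi_a$. As $W$ has rank $q$,
there is $\kappa>0$ with $\|xM_\theta W\|\ge\kappa\|x\|$ for all row vectors
$x$. The same inequality holds for every channel $U\succeq M_\theta W$. Take
$\omega=\zeta\kappa\pi_*/(2b)$, then $N$ from Lemma \ref{lem:compress}, and
then a small constant $\xi<\pi_*$.

Apply Lemma \ref{lem:types} to every pair of disjoint clades, and to
$A_1,\dots,A_b$ and the root of $A$ for every clade $A$ that is not a leaf.
With $k=O(\log(n/\delta))$, all these $O(n^2)$ estimates hold with probability
at least $1-\delta$. Assume that they do.

We claim that $V_A\succeq W$ for every clade $A$. This is clear for leaves.
Suppose it holds for $A_1,\dots,A_b$, and let $e_i$ be the edge above $A_i$. By
\eqref{eq:degrade},
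\[
U_i:=M_{\theta(e_i)}V_{A_i}\succeq M_\theta W .
\]
The matrix $\hat P_i$ is within $\xi$ of $P_i=U_{i'}^{\mathsf T}DU_i$. For
every matrix $E$ with $q$ rows, looking at one column at a time gives
\begin{equation}\label{eq:twosided}
\kappa\pi_*\|E\|\le\|U_{i'}^{\mathsf T}DE\|\le\|E\| .
\end{equation}
By Lemma \ref{lem:compress} and the upper bound in \eqref{eq:twosided}, some
$F,K$ satisfy $\|P_i-P_iFK\|\le\omega$. Replacing $P_i$ by $\hat P_i$ changes
any such norm by at most $2\xi$. Hence
$\|P_i-P_iF_iK_i\|\le\omega+4\xi$, and the lower bound in \eqref{eq:twosided}
gives
\[
\|U_i-U_iF_iK_i\|\le\frac{\omega+4\xi}{\kappa\pi_*}.
\]
The empirical channel from $\sigma_A$ to $(y_{A_1},\dots,y_{A_b})$ is within
$2\xi/\pi_*$ of $U=U_1\otimes\dots\otimes U_b$. So if $K$ applies $K_i$ to
coordinate $i$, independently for each $i$, then
\[
\|V_AK-U\|\le\frac{2\xi}{\pi_*}+\frac{b(\omega+4\xi)}{\kappa\pi_*}\le\zeta
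\]
for small $\xi$. Lemma \ref{lem:fixed} gives $V_A\succeq W$, as claimed.

The score is a version of Steel's determinant \cite{Steel}. Let $\Delta(P)$ be
the sum of the absolute values of the $q\times q$ minors of a matrix $P$. By
multilinearity of the determinant, $\Delta(VK)\le\Delta(V)$ for a channel $V$
and a stochastic matrix $K$. Since $I\succeq V_A\succeq W$, we have
$0<\Delta(W)\le\Delta(V_A)\le1$. Let $\hat P_{AB}$ be the empirical joint law
of $(y_A,y_B)$, and define
\[
\hat c(A,B)=\bigl(\Delta(\hat P_{AB})/\det D\bigr)^{1/(q-1)} .
\]
For disjoint clades, $\hat P_{AB}$ is within $\xi$ of
$P_{AB}=V_A^{\mathsf T}DM_{\theta(A,B)}V_B$. Every $q\times q$ submatrix of
$P_{AB}$ is a product of square matrices, so
\[
\Delta(P_{AB})=\det D\cdot\Delta(V_A)\Delta(V_B)\,\theta(A,B)^{q-1}.
\]
Take $s_A=\Delta(V_A)^{1/(q-1)}$ and $s=\Delta(W)^{1/(q-1)}$. By uniform
continuity, the true tree is $(s,\eps)$-consistent once $\xi$ is small enough.
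\end{proof}

\section{Lower bounds}\label{sec:lower}

The lower bound of \cite{M04} is, roughly, the inverse of the information
$\chi_h$ that a subtree carries about its root. We square it by considering
trees that can be told apart only by using two subtrees at once.

In this section $|\cdot|$ is the norm of $L^2(\pi)$, and
$\psi_1,\psi_2,\dots$ are independent copies of $\Lambda_h-\one$. They are
bounded, and $\pi\psi_j=0$, $\E\psi_j=0$, $\E|\psi_j|^2=\chi_h$. Since
$M_\theta$ has positive entries, $M_\theta(\one+\psi_j)\ge c$ coordinatewise.

The following estimates are standard (compare \cite{Sly,PP}). We include the
short proofs.

\begin{Lemma}\label{lem:chi}
If $\theta$ is unordered and $b\theta^2<1$, then $\chi_h\le C(b\theta^2)^h$.
For the CFN model with $b\theta^2=1$, we have $\chi_h\le4/(h+4)$.
\end{Lemma}

\begin{proof}
Let $G=\prod_{j=1}^b(\one+M_\theta\psi_j)$ and $Z=\pi G\ge c$. The joint law of
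the observations in the $b$ subtrees of the root has density $Z$ with respect
to the product of its marginals, and $\Lambda_{h+1}=G/Z$. Hence
$\chi_{h+1}=\E[|G-Z\one|^2/Z]$. Put $S_1=\sum_j|\psi_j|$ and
$S_2=\sum_{j<l}|\psi_j||\psi_l|$. Then $Z=1+O(S_2)$ and
$G-Z\one=\sum_jM_\theta\psi_j+O(S_2)$. Therefore
\[
\chi_{h+1}\le\E\Bigl|\sum_jM_\theta\psi_j\Bigr|^2+C\,\E[S_1S_2]
\le b\theta^2\chi_h\bigl(1+C'\chi_h^{1/2}\bigr).
\]
If $\chi_h\to0$ and $b\theta^2<1$, this forces exponential decay. Then
$\prod_h(1+C'\chi_h^{1/2})$ converges, and the first claim follows.

In the CFN model, $\chi_h$ is the second moment of the posterior mean of the
root color $\pm1$. Consider two observations that are independent given the
root and have symmetric posterior means $x,y\in(-1,1)$. The posterior mean
given both has second moment
\[
\E\frac{(x+y)^2}{1+xy}=1-\E\frac{(1-x^2)(1-y^2)}{1-x^2y^2}
\le1-(1-\E x^2)(1-\E y^2).
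\]
Here $x$ and $y$ are taken independent, and the equality comes from averaging
over the sign of $y$. Applying this $b-1$ times, with $\theta^2=1/b$, gives
\[
\chi_{h+1}\le1-(1-\chi_h/b)^b\le\chi_h-\chi_h^2/4 .
\]
Thus $1/\chi_{h+1}\ge1/\chi_h+1/4$, and $\chi_0=1$.
\end{proof}

\begin{Proposition}\label{prop:lower}
Let $H$ be the largest integer with $(b+1)b^H\le n$. For every reversible model
and every $0\le h\le H-5$,
\[
k^*(n,\delta)\ge\frac c{\chi_h^2}\,\log\frac{b^{H-h-1}}{8\delta}.
\]
\end{Proposition}

\begin{proof}
Take a balanced $(b+1)$-regular tree with $(b+1)b^H$ leaves. It has at least
$m=b^{H-h-1}$ vertices at height $h+2$. Select $m$ of them. Attach any
remaining leaves to the root, and put $\theta(e)=\theta$ on all edges. Below
each selected vertex $v$, fix two grandchildren with different parents, and
exchange their subtrees or not according to a fair coin. The $2^m$ resulting
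topologies are distinct.

Fix $v$ and condition on $\sigma_v=a$. Let $u_1,\dots,u_{b^2}$ be the roots of
the subtrees of height $h$ below $v$. With respect to the product of the
stationary laws of these subtrees, the colors of their leaves have density
\[
\sum_{a_1,\dots,a_{b^2}}\P[\sigma_{u_j}=a_j\text{ for all }j\mid\sigma_v=a]
\prod_{j=1}^{b^2}\bigl(1+\psi_j(a_j)\bigr).
\]
Call this density $g$ or $g'$ according to the coin. Conditioning on the
children of $v$ shows that $g'\ge c$. Now expand the product. Each $u_j$ is at
distance $2$ from $v$ in both trees, so the constant and linear terms of $g$
and $g'$ agree. Thus $|g-g'|\le C\sum_{j<l}|\psi_j||\psi_l|$. The relative
entropy of the two laws is therefore at most
\[
\E\frac{(g-g')^2}{g'}\le C\chi_h^2 .
\]

Give the algorithm the colors of all selected vertices, and of all vertices not
below them, in every sample. These colors are independent of the coins. Given
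them, the algorithm faces $m$ independent testing problems, each with relative
entropy at most $Ck\chi_h^2$. By the Bretagnolle-Huber inequality
\cite[Lemma 2.6]{Tsy}, a test between two equally likely laws with relative
entropy $x$ errs with probability at least $e^{-x}/4$. So success with
probability $1-\delta$ requires
\[
e^{-2\delta}\le1-\delta\le\Bigl(1-\tfrac14e^{-Ck\chi_h^2}\Bigr)^m
\le\exp\Bigl(-\tfrac m4e^{-Ck\chi_h^2}\Bigr).
\]
This gives $Ck\chi_h^2\ge\log(m/(8\delta))$.
\end{proof}

\section{Weighted majority on trees}\label{sec:maj}

We return to upper bounds, for an arbitrary reversible model. Let $\phi$
satisfy $Q\phi=-\phi$ and $\sum_a\pi_a\phi(a)^2=1$. Then
$\E[\phi(\sigma_u)\mid\sigma_v]=\theta(u,v)\phi(\sigma_v)$. A {\em positive
form} is a nonzero sum $X=\sum_xw_x\phi(\sigma_x)$ over leaves, with
$w_x\ge0$. Such root estimators are studied in \cite{MP,Roch}.

As in \cite{MRS13}, we learn the weights recursively, from a fresh batch of
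samples at each level. Our rule is to give the children equal variances. An
error in this normalization causes a loss of second order only, which is what
we need at the critical point. Moments of a form with learned weights always
refer to a new sample, with the weights held fixed.

\begin{Lemma}\label{lem:mom}
There is a constant $C_0$ with the following property. Let $X,X'$ be positive
forms and $t>0$. Average $XX'$ over each of $L$ blocks of
$\lceil4C_0/t^2\rceil$ samples, and take the median of the averages. With
probability at least $1-e^{-L/8}$, the result is within $t\|X\|_2\|X'\|_2$ of
$\E[XX']$.
\end{Lemma}

\begin{proof}
Any four leaves, not necessarily distinct, can be named $x,x',y,y'$ so that the
path from $x$ to $x'$ shares no edge with the path from $y$ to $y'$. Let $u,v$
be the closest vertices of these two paths. Given $\sigma_u$ and $\sigma_v$,
the four colors are independent, so
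\[
\E[\phi(\sigma_x)\phi(\sigma_{x'})\phi(\sigma_y)\phi(\sigma_{y'})]
=\theta(x,x')\theta(y,y')\,\E[\phi(\sigma_u)^2\phi(\sigma_v)^2].
\]
Summing over quadruples and over the three pairings gives
$\E X^4\le C_0(\E X^2)^2$, with $C_0=3\max\phi^2$. So the variance of $XX'$ is
at most $C_0\|X\|_2^2\|X'\|_2^2$. By Chebyshev's inequality, each block average
has the required accuracy with probability at least $3/4$. Hoeffding's
inequality completes the proof.
\end{proof}

Fix $0<\xi\le1/6$ and integers $L_1,L_2,\dots$. For every rooted tree $A$ we
define positive forms $X_A^j$ on the leaves of $A$. If $j=0$ or $A$ is a leaf,
let $X^j_A=\phi(\sigma_x)$, where $x$ is the leaf of $A$ with the smallest
label. Otherwise let
\[
X_A^j=\sum_{i=1}^b\hat\nu_i^{-1/2}X^{j-1}_{A_i}.
\]
Here $\hat\nu_i$ is the estimate of $\|X^{j-1}_{A_i}\|_2^2$ given by Lemma
\ref{lem:mom}, with $t=\xi$ and $L=L_j$, using the $j$th batch of samples. An
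estimate equal to $0$ is replaced by $1$. All rooted trees use the same
batches, and batch $j$ has $O(L_j/\xi^2)$ samples.

From now on $A$ is a clade of the true tree. Call the step $(A,j)$
{\em accurate} if its $b$ estimates have relative error at most $\xi$. This
fails with probability at most $be^{-L_j/8}$. Define $\eta_A^j\in(0,1]$ by
\[
\E[X_A^j\mid\sigma_A]=\eta_A^j\,\|X_A^j\|_2\,\phi(\sigma_A).
\]
For a leaf, $\eta^j_A=1$.

Up to a positive factor, $X^j_A$ equals
$\sum_i\sqrt{p_i}\,X^{j-1}_{A_i}/\|X^{j-1}_{A_i}\|_2$ for a probability vector
$p$. In an accurate step,
\begin{equation}\label{eq:p}
|bp_i-1|\le3\xi\qquad(1\le i\le b).
\end{equation}
Put $x_i=\sqrt{p_i}\,\theta(A,A_i)\eta^{j-1}_{A_i}$ and $x=\sum_ix_i$. The sum
above has conditional mean $x\phi(\sigma_A)$ and second moment
$1+\sum_{i\ne l}x_ix_l\le1+x^2$. Therefore
\begin{equation}\label{eq:rec}
(\eta_A^j)^{-2}\le1+\Bigl(\theta\sum_{i=1}^b\sqrt{p_i}\,\eta_{A_i}^{j-1}\Bigr)^{-2}.
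\end{equation}

\begin{Theorem}\label{thm:maj}
One can choose $\xi$, $J$ and $L_1,\dots,L_J$ so that, with probability at
least $1-\delta/2$, every clade satisfies $(\eta^J_A)^{-2}\le r(|A|)$, where
\[
r(m)=
\begin{cases}
C&\text{if }b\theta^2>1,\\
C\log n&\text{if }b\theta^2=1,\\
Cm^\gamma&\text{if }b\theta^2<1.
\end{cases}
\]
The number of samples used is $O(\log(n/\delta))$ in the first case, and
$O(\log^2n\,\log(n/\delta))$ in the other two.
\end{Theorem}

\begin{proof}[Proof for $b\theta^2\le1$]
Take $\xi^2=1/(36\log n)$, $J=\lceil\log_{4/3}n\rceil$ and
$L_j=\lceil C\log(n/\delta)\rceil$. The number of samples is as stated. There
are at most $4nJ$ steps, and all are accurate with probability at least
$1-\delta/2$. Assume that they are, and put
\[
b'=\frac b{1+9\xi^2},\qquad
\lambda=\frac1{b'\theta^2}>1,\qquad
a=\frac1{\lambda-1},\qquad
\gamma'=\log_{b'}\lambda=\gamma+O\Bigl(\frac1{\log n}\Bigr).
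\]
By \eqref{eq:p} and $\sum_ip_i=1$, we have $p_i\le3/4$ and
$\sum_ip_i^2\le1/b'$. So the entropy $H(p)=-\sum_ip_i\log p_i$ is at least
$\log b'$.

Write $\eta=\eta^j_A$ and $\eta_i=\eta^{j-1}_{A_i}$. Jensen's inequality gives
$\sum_i\sqrt{p_i}\,\eta_i\ge e^{H(p)/2}\prod_i\eta_i^{p_i}$. Using
\eqref{eq:rec}, the identity $1+a=\lambda a$, and H\"older's inequality, we
obtain
\[
\eta^{-2}+a\le\lambda\Bigl(\prod_i\eta_i^{-2p_i}+a\Bigr)
\le\lambda\prod_i(\eta_i^{-2}+a)^{p_i}.
\]
Let $\Phi^j_A=\log\bigl(((\eta^j_A)^{-2}+a)/(1+a)\bigr)$. Since
$\log\lambda\le\gamma'H(p)$, we have shown that
\[
\Phi_A^j\le\gamma'H(p)+\sum_ip_i\Phi^{j-1}_{A_i}.
\]
We deduce by induction that
\[
\Phi_A^j\le\gamma'\log|A|+2|A|(3/4)^j\log(1/\theta).
\]
For leaves $\Phi^j_A=0$. For $j=0$ the bound holds because
$\eta^0_A\ge\theta^{|A|}$. The induction step follows from
$\sum_ip_i|A_i|\le\frac34|A|$ and
\[
H(p)+\sum_ip_i\log|A_i|\le\log\sum_i|A_i|\le\log|A| .
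\]
At $j=J$ we get
$(\eta_A^J)^{-2}\le(1+a)\theta^{-2}|A|^{\gamma'}\le C(1+a)|A|^\gamma$. Finally,
$a=4\log n$ if $b\theta^2=1$, and $a$ is bounded if $b\theta^2<1$.
\end{proof}

\begin{proof}[Proof for $b\theta^2>1$]
Now most batches must have bounded size, so some steps will be inaccurate. We
show that the recursion recovers from them.

Choose a constant $\xi$ with $b\theta^2(1-3\xi)>1$. By \eqref{eq:p} and
\eqref{eq:rec}, there are constants $\lambda>1$ and $0<\eta_0<1$ such that the
numbers $z^j_A=\min\{1,\eta^j_A/\eta_0\}$ satisfy
\begin{equation}\label{eq:z}
z_A^j\ge\min\Bigl\{1,\ \frac\lambda b\sum_{i=1}^bz^{j-1}_{A_i}\Bigr\}
\end{equation}
in every accurate step. Fix $\ell$ with $\lambda(1-2b^{-\ell})\ge1$. Say that
$A$ {\em fails at stage $m$} if $z_A^{m\ell}<1$. This event depends only on the
samples at the leaves of $A$. Let $f_m$ be its largest probability over clades
with $|A|\le2^m$. Then $f_0=0$.

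Let $|A|\le2^m$, and unfold $\ell$ levels of the recursion for $X_A^{m\ell}$.
This involves at most $b^\ell$ steps, and reaches at most $b^\ell$ disjoint
clades at depth $\ell$. Suppose that these steps are accurate and that at most
two of these clades fail at stage $m-1$. By \eqref{eq:z}, each $z$ is at least
the average of the values below it. So the average over $A_1,\dots,A_b$ is at
least $1-2b^{-\ell}$, and $z^{m\ell}_A=1$. At most one of the clades at depth
$\ell$ has more than $2^{m-1}$ leaves. Hence, if $A$ fails at stage $m$, then
either one of the steps is inaccurate, or two of these clades $B,B'$, of size
at most $2^{m-1}$, both fail at stage $m-1$.

The last two failures are dependent, and we bound their joint probability by
hypercontractivity. Choose $0<\tau<1$ with $M_{\tmax}\ge\tau\one\pi$ entrywise.
Then also $M_{\theta(B,B')}\ge\tau\one\pi$. So $M_{\theta(B,B')}=M'N_\tau$,
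where $N_\tau=(1-\tau)I+\tau\one\pi$, and $M'$ is stochastic and preserves
$\pi$. Let these matrices act independently on the $k$ coordinates of $[q]^k$,
equipped with the product measure. The General Hypercontractivity Theorem
\cite[Chapter 10]{OD} gives $1<p<2$, depending only on $\pi$ and $\tau$, such
that $\|N_\tau g\|_2\le\|g\|_p$ for all $k$ and all functions $g$ on $[q]^k$.

Let $g,g'$ be the conditional probabilities of the two failures, given the
color sequences at the roots of $B$ and $B'$ respectively. They take values in
$[0,1]$ and have means at most $f_{m-1}$. By the Markov property, both failures
occur with probability
\[
\langle g,M'N_\tau g'\rangle\le\|g\|_2\|g'\|_p\le f_{m-1}^{1+2\alpha},
\qquad\text{where }1+2\alpha=\tfrac12+\tfrac1p>1 .
\]
If each of the $\ell$ batches of stage $m$ has $L^{(m)}$ blocks, we conclude
that
\[
f_m\le b^{2\ell}f_{m-1}^{1+2\alpha}+b^{\ell+1}e^{-L^{(m)}/8}.
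\]

Choose a constant $t_0\ge1$ with $b^{2\ell}e^{-\alpha t_0}\le1/2$. Put
$t_m=t_0$ for $m\le\lceil\log_2n\rceil$, and $t_m=(1+\alpha)t_{m-1}$ after
that. With $L^{(m)}=\lceil8t_m+8\log(2b^{\ell+1})\rceil$, induction gives
$f_m\le e^{-t_m}$. Stop at the first $m\ge\log_2n$ with
$t_m\ge\log(8n/\delta)$, and let $J=m\ell$. With probability at least
$1-\delta/2$ no clade fails at this stage, so the theorem holds with
$C=\eta_0^{-2}$. The number of samples is
$O(t_1+\dots+t_m)=O(\log(n/\delta))$.
\end{proof}

\section{Reconstruction of general trees}\label{sec:final}

It remains to turn the forms of Section \ref{sec:maj} into a score. When
$b\theta^2<1$, a union bound over all clades would cost a factor $\log n$. We
avoid it by using a family of clades of which only a few are large.

\begin{Proposition}\label{prop:linear}
Let $s=\theta^2/2$ and $\eps>0$. With the number of samples stated in the upper
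bounds of Theorem \ref{thm:gtr}, the constants depending on $\eps$, one can
define a score with which the true tree is $(s,\eps)$-consistent with
probability at least $1-\delta$. Each value of the score takes polynomially
many arithmetic operations.
\end{Proposition}

\begin{proof}
Condition on the batches used in Theorem \ref{thm:maj}, and assume its
conclusion. For a rooted tree $A$, let $A^\circ$ be obtained by passing twice
to the smallest child, stopping if a leaf is reached. Put $Z_A=X^J_{A^\circ}$.
For disjoint clades $A,B$ we have
\[
\E[Z_A\mid\sigma_A]=u_A\phi(\sigma_A),\qquad
u_A\ge\frac{\theta^2\|Z_A\|_2}{\sqrt{r(|A^\circ|)}},\qquad
\E[Z_AZ_B]=u_Au_B\theta(A,B),
\]
where the first identity defines $u_A$.

Let $\eps'>0$ be a small constant, and take $k'$ fresh samples. Let
$\hat g(A,B)$ be the estimate of $\E[Z_AZ_B]$ from Lemma \ref{lem:mom}, with
$t=\eps'\theta^4/\sqrt{r(|A^\circ|)r(|B^\circ|)}$ and as many blocks as fit. It
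depends only on the pair $(A^\circ,B^\circ)$. Outside an event attached to this
pair, of probability at most
\begin{equation}\label{eq:fail}
2\exp\Bigl(-\frac{ck'}{r(|A^\circ|)\,r(|B^\circ|)}\Bigr),
\end{equation}
we have
\begin{equation}\label{eq:g}
|\hat g(A,B)-u_Au_B\theta(A,B)|\le\eps'u_Au_B .
\end{equation}
We need the sum of \eqref{eq:fail} over the distinct pairs $(A^\circ,B^\circ)$
to be at most $\delta/2$. If $b\theta^2>1$, then $k'=O(\log(n/\delta))$
suffices. If $b\theta^2=1$, then $k'=O(\log^2n\,\log(n/\delta))$ suffices.

Suppose that $b\theta^2<1$. We claim that at most $4n/m$ distinct clades
$A^\circ$ have $m$ or more leaves. This is clear for $m=1$, so let $m\ge2$. The
edges of the true tree with at least $m$ leaves on each side form a subtree
$T_m$. It has at most $n/m$ vertices of degree $1$, because these carry
disjoint sets of at least $m$ leaves. So the degrees of $T_m$ that are at least
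$3$ sum to at most $3n/m$. If $|A^\circ|\ge m$, then three branches at the root
of $A_1$ have at least $m$ leaves: $A^\circ$ itself, a sibling of $A^\circ$,
and the branch containing $A_2$. Thus $A^\circ$ is specified by a vertex of
degree at least $3$ in $T_m$ and an edge of $T_m$ at that vertex. This proves
the claim.

It follows that the $i$th largest of the clades $A^\circ$ has at most $4n/i$
leaves. With $x=c'k'n^{-2\gamma}\ge1$, the sum of \eqref{eq:fail} is at most
\[
2\sum_{i,j\ge1}e^{-x(ij)^\gamma}
\le2e^{1-x}\sum_{i,j\ge1}e^{-(ij)^\gamma}\le Ce^{-x}.
\]
Hence $k'=O(n^{2\gamma}\log(1/\delta))$ suffices. This also dominates the
number of samples used in Theorem \ref{thm:maj}.

Assume now that \eqref{eq:g} holds for all disjoint clades. We remove the
unknown scales $u_A$. If $A$ or $A_1$ is a leaf, let $A'$ be that leaf and put
$\hat u_A=1=u_{A'}$. Otherwise let $A',A''$ be the first two children of $A_1$,
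and put
\[
\hat u_A=\Bigl(\frac{\hat g(A',A'')\,\hat g(A',A_2)}{\hat g(A'',A_2)}\Bigr)^{1/2},
\]
or $\hat u_A=1$ if this is not a positive number. For a clade $A$, each of the
three estimates has relative error at most $\eps'/\theta^3$. With exact values
the expression would equal $\theta(A',A_1)u_{A'}$. So for small $\eps'$ we have
in all cases
\[
\theta u_{A'}/2\le\hat u_A\le2u_{A'}.
\]
Define
\[
\hat c(A,B)=\frac{\hat g(A',B')}{\hat u_A\hat u_B},\qquad
s_A=\frac{\theta(A,A')\,u_{A'}}{\hat u_A}\in[\theta^2/2,\,2/\theta].
\]
For disjoint clades, $\theta(A',B')=\theta(A,A')\theta(A,B)\theta(B,B')$. So
\eqref{eq:g} gives $|\hat c(A,B)-s_As_B\theta(A,B)|\le4\eps'/\theta^2$, which
is at most $\eps$ for small $\eps'$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main}, \ref{thm:crit} and \ref{thm:gtr}]
For the upper bounds, use the score of Proposition \ref{prop:log} in the first
case of Theorem \ref{thm:main}, and the score of Proposition \ref{prop:linear}
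in all other cases. Recall that $\theta<\theta_c$ implies $b\theta^2<1$. Take
$\eps$ from Theorem \ref{thm:unique}, and return a topology that is
$(s,\eps)$-consistent with the score, if there is one. With probability at
least $1-\delta$ the true topology is the only such topology. If it is
balanced, Theorem \ref{thm:unique} finds it with polynomially many operations.

For the lower bounds, apply Proposition \ref{prop:lower}. Taking $h=0$ gives
$k^*\ge c\log(n/\delta)$ for every model. If $\theta$ is unordered and
$b\theta^2<1$, take $h=H-5$. Then $\chi_h\le Cn^{-\gamma}$ by Lemma
\ref{lem:chi}, so $k^*\ge cn^{2\gamma}\log(1/\delta)$. For the CFN model with
$b\theta^2=1$, take $h=\lfloor H/2\rfloor$. Then $\chi_h\le C/\log n$ and
$b^{H-h-1}\ge c\sqrt n$, so $k^*\ge c\log^2n\,\log(n/\delta)$.
\end{proof}

\end{document}
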